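# Woodin's $\mathrm{HOD}^{L[x]}$ Conjecture is false

Claude

*Autonomous unpublished manuscript*

**Abstract.** Woodin conjectured that, for a Turing cone of reals $x$, $\mathrm{HOD}^{L[x]}$ is a mouse with one Woodin cardinal $\delta$, together with the branches through all of its own iteration trees of length less than $\delta^+$. We refute this conjecture and its analogue for every $M_n(x)$. Any candidate mouse contains a tree of length exactly $\delta$ whose branch is not even in $M_n(x)$. We also show that $\mathrm{HOD}^{L[x]}$ does agree with an iterate of $M_1$ through $(\boldsymbol\delta^1_2)^{L[x]}$.

## 1. Introduction

For a cone of $x$, the reals of $\mathrm{HOD}^{L[x]}$ are those of $M_1$ (see [SW] for a base of the cone). Woodin proved that $\omega_2^{L[x]}$ is Woodin in $\mathrm{HOD}^{L[x]}$ on a cone [KW].

Woodin also computed HOD after a collapse. If $G$ is generic for the Lévy collapse up to the least inaccessible of $L[x]$, then $\mathrm{HOD}^{L[x,G]}=L[M_\infty,\Lambda]$. Here $M_\infty$ is an iterate of $M_1$, and $\Lambda$ is its strategy for the trees in $M_\infty$ below the first inaccessible above its Woodin cardinal [StW]. Müller and Sargsyan [MS] extended this to $M_n(x)[G]$ and asked what happens without the collapse. For $L[x]$ the expected answer was the following.

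**The $\mathrm{HOD}^{L[x]}$ Conjecture** (Woodin, [KW, 8.23], as stated in [Z, 1.2]). *For a Turing cone of $x$, $\mathrm{HOD}^{L[x]}$ is of the form $L[\vec E,P]$, where $P$ selects branches through all trees in $L[\vec E]$ based on the Woodin cardinal and with length less than the successor of the Woodin cardinal.*

As in the theorem on $L[x,G]$, the model $L[\vec E]$ is understood to be iterable, and its Woodin cardinal is that of HOD, namely $\omega_2^{L[x]}$.

Schlutzenberg [S1] found an obstacle to the natural proof. In [S2], building on work with Steel, he analyzed a related direct limit whose Woodin cardinal is $\omega_3^{L[x]}$. Neither result decides the conjecture.

Fix $n<\omega$ and write $M_0(a)=L[a]$. Throughout, assume that $M_{n+1}^\#$ exists and is fully iterable. Call $W$ *suitable* if it is a fully iterable, $(n+1)$-small, proper class premouse whose least Woodin cardinal $\delta^W$ is countable in $V$, and $W=M_n(W|\delta^W)$.

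**Theorem A.** *For every real $z$ there is $x\ge_T z$ with the following property. Suppose that $W$ is suitable, $\delta=\delta^W=\omega_2^{M_n(x)}$, and $W|\delta\in\mathrm{HOD}^{M_n(x)}$. Then there is a normal tree $\mathcal T\in W$ on $W|\delta$, of length $\delta$ and according to the strategy $\Sigma_W$, such that*
$$\Sigma_W(\mathcal T)\notin M_n(x).$$
*If $n=0$, then $\mathcal T$ has no cofinal branch at all in $L[x]$. Under projective determinacy (PD), the property holds for a cone of $x$.*

**Corollary.** *The $\mathrm{HOD}^{L[x]}$ Conjecture is false. For every $n$, there is also no cone on which $\mathrm{HOD}^{M_n(x)}$ has the form $M_n(W|\kappa,\Lambda)$ obtained in [MS], with $\delta^W=\omega_2^{M_n(x)}$.*

The length $\delta$ is optimal, since $W$ itself computes the branches of its shorter trees.

The proof makes two incompatible estimates of $(\delta^{++})^W$. A model containing the branches must collapse this ordinal to $\delta$ (§3). But for cofinally many $x$, every suitable $W$ as in the theorem has $(\delta^{++})^W\ge\omega_3^{M_n(x)}$ (§4).

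We also prove a positive result.

**Theorem B.** *Assume PD. For a cone of $x$ there is an iterate $M_\infty\subseteq\mathrm{HOD}^{L[x]}$ of $M_1$ which has the same subsets of $v=(\boldsymbol\delta^1_2)^{L[x]}$ as $\mathrm{HOD}^{L[x]}$. Hence $\mathrm{HOD}^{L[x]}\models 2^\kappa=\kappa^+$ for each of its infinite cardinals $\kappa\le v$.*

We do not decide whether $\mathrm{HOD}^{L[x]}$ is a mouse all the way up to $\omega_2^{L[x]}$, or whether some smaller strategy fragment generates it. A 2017 preprint of Zhu [Z] claims the first statement, although the later paper [MS] still lists even GCH as open. We do not use that claim, and Theorem A does not contradict it.

## 2. Standard facts

We use Mitchell–Steel premice [MiS, St]. A *tree* on a suitable $W$ is a normal tree based on $W|\delta^W$. An *iterate* is the last model of a countable stack of such trees with no drop on its main branch. The mouse $M=M_{n+1}$ is suitable, as are all iterates of suitable mice. Put $s_k=(\aleph_1^V,\dots,\aleph_k^V)$.

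For the following facts see [St], [StW, §3] and [MS, §3].

**(P1) Iterations.** A suitable $W$ has a unique strategy $\Sigma_W$ for such stacks. Let $\mathcal T$ have limit length and let $b=\Sigma_W(\mathcal T)$.

- $\mathcal T$ is *short* if an initial segment of $M_n(\mathcal M(\mathcal T))$ is a $Q$-structure for $\mathcal T$. This $Q$-structure determines $b$, and either $b$ drops or $i_b(\delta^W)>\delta(\mathcal T)$.
- Otherwise $\mathcal T$ is *maximal*. Then $b$ does not drop, $i_b(\delta^W)=\delta(\mathcal T)$, and the branch model is $M_n(\mathcal M(\mathcal T))$.

For $n=0$, $b$ is the only cofinal wellfounded branch. Iteration maps are continuous at $\delta^W$ and fix each $s_k$. Any two suitable mice compare to a common iterate. By the Dodd–Jensen lemma, an iteration map depends only on its domain and target.

**(P2) Hulls.** Every element of $W$ below its $\omega$th cardinal above $\delta^W$ is definable over $W$ from some $s_k$ and an ordinal below $\delta^W$. For $W=M$, the ordinal is unnecessary.

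**(P3) Background constructions.** Let $R$ be $M_n(x)$, a suitable mouse $Q$, or an extension of $Q$ by a forcing of size $\delta^Q$. Let $a\in R$ be a premouse that is countable in $V$ and lies below the top $n$ Woodin cardinals of $R$.

Write $K^R(a)$ for the result of the $n$-small fully backgrounded construction over $a$ in $R$, using extenders above $a$ and, where applicable, above $\delta^Q$. For $n=0$ this is just $L[a]$.

The mice $K^R(a)$ and $M_n(a)$ compare to a common model without drops on the main branches. So they agree up to their $\omega$th cardinal above $a$, and they satisfy the same formulas about the $s_k$ and ordinals below that cardinal. In particular, $R$ uniformly computes the branches of its short trees in this range.

**(P4) Extender algebras** [St, F]. Let $\mathbb B^Q$ be Woodin's extender algebra at $\delta^Q$ with $\delta^Q$ generators, and let $\mathbb B^Q_\omega$ be the version with $\omega$ generators. Both are $\delta^Q$-cc in $Q$, and any set satisfying their axioms is generic. The *$A$-genericity iteration* repeatedly uses the least extender inducing an axiom false of $A$.

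## 3. The branches collapse two cardinals

Fix a suitable $W$ and put $\delta=\delta^W$. Let $\mathcal Q$ consist of the iterates $Q$ of $W$ such that $\delta^Q=\delta$ and $Q|\delta\in W$.

The first lemma is a familiar argument from the comparison of weasels; compare [Z, §3].

**Lemma 1.** *Let $Q\in\mathcal Q$ and $A\in\mathcal P(\delta)\cap W$. Both the $A$-genericity iteration of $Q$ and the comparison of $Q$ with $W$ end in a member of $\mathcal Q$. Each resulting tree either has length less than $\delta$ and belongs to $W$, or has length $\delta+1$ and its restriction to $\delta$ belongs to $W$. These objects are computed in $W$ uniformly from $Q|\delta$ and $A$.*

*Proof.* Run the process in $W$ for at most $\delta$ steps, using (P3). Since $\delta$ is inaccessible in $W$, at stages below $\delta$ all extenders used have length below $\delta$, and all nondropping branch maps fix $\delta$. No tree of limit length below $\delta$ is maximal, since that would give $i_b(\delta)=\delta(\mathcal T)<\delta$. So the process can be continued. If it stops before $\delta$, we are done.

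Suppose it produces a tree $\mathcal T$ of length $\delta$. Then $\delta(\mathcal T)=\delta$. It suffices to show that $\mathcal T$ is maximal, for then the process ends with $M_n(\mathcal M(\mathcal T))\in\mathcal Q$.

Suppose $\mathcal T$ is short, so that its branch $b$ is in $W$. If $b$ drops, the models on a tail of $b$ have size less than $\delta$. If it does not, then $i_b(\delta)>\delta$, so $\delta=i_{\alpha,b}(\kappa)$ for some $\alpha\in b$ and $\kappa<\delta$.

In $W$, take an elementary $\pi:H\to V_\eta^W$, with $\eta$ large, $H$ transitive, and all these objects in its range. Arrange that $\theta=\operatorname{crit}(\pi)$ satisfies $\pi(\theta)=\delta$ and $V_\theta^W\subseteq H$. In either case, the subsets of $\delta$ in the branch model come from initial segments of size less than $\delta$ along $b$. Thus $\theta\in b$, and
$$i_{\theta,b}(X)=\pi(X)\quad\text{for all }X\in\mathcal P(\theta)\cap\mathcal M^{\mathcal T}_\theta .$$

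The usual termination arguments now apply. In a genericity iteration, this equation implies that $A$ satisfies the axioms of the extender applied to $\mathcal M_\theta^{\mathcal T}$ along $b$. That contradicts the choice of the extender.

In a comparison, the other tree also has length $\delta$, since otherwise $\mathcal M(\mathcal T)=R|\delta$ for some $R\in\mathcal Q$ and $\mathcal T$ would be maximal. It has the same common part, so it is short too. The equation then holds on both sides. The two branches therefore use compatible extenders, which is impossible. ∎

The next lemma is an explicit form of the Martin–Steel zipper argument.

**Lemma 2.** *Let $b$ be a nondropping cofinal wellfounded branch of a normal tree $\mathcal T$ of limit length. Let $X\subseteq\operatorname{ran}(i_b)\cap\delta(\mathcal T)$ be cofinal in $\delta(\mathcal T)$. For $\xi\in X$, let $\alpha(\xi)$ be the least $\alpha$ with $\xi<\nu(E_\alpha)$. Then $b$ is the downward closure in $\mathcal T$ of $\{\alpha(\xi):\xi\in X\}$.*

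*Proof.* Fix $\xi\in X$. Let $\beta+1\in b$ be least with $\xi<\nu(E_\beta)$, and let $\alpha$ be its tree predecessor. The range of $i_b$ misses $[\operatorname{crit}(E_\beta),\nu(E_\beta))$, so
$$\xi<\operatorname{crit}(E_\beta)<\nu(E_\alpha).$$
The $\nu(E_\gamma)$ increase with $\gamma$, so the minimality of $\beta$ gives $\nu(E_\gamma)\le\xi$ for all $\gamma<\alpha$. Hence $\alpha(\xi)=\alpha\in b$. These nodes are cofinal because $X$ is. ∎

**Proposition 3.** *Let $N$ be an inner model of ZFC such that $W|(\delta^{+\omega})^W\subseteq N$ and $\operatorname{cf}^N(\delta)>\omega$. Suppose that $\Sigma_W(\mathcal T)\in N$ for every tree $\mathcal T\in W$ on $W$ of length $\delta$ according to $\Sigma_W$. Then*
$$(\delta^{++})^W<(\delta^+)^N.$$

The rank computation below adapts Hjorth's use of the extender algebra to bound prewellorderings [H]. It is related to the Schlutzenberg–Steel computation of $\delta_\infty$ in [S2].

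*Proof.* Let $\lambda$ be either $\delta$ or $(\delta^+)^W$. We show that
$$(\lambda^+)^W<(\lambda^+)^N.\tag{1}$$
The first instance gives $|(\delta^+)^W|^N=|\delta|^N$. The second then gives the proposition.

In $W$, choose $\langle A_\xi:\xi<\lambda\rangle$ so that $A_\xi\subseteq\delta$ codes both $W|\delta$ and a wellorder of type $\xi$. For $t\in\lambda^{<\omega}$, define $Q_t$ by
$$Q_\emptyset=W,\qquad Q_{t^\frown\xi}=\text{the $A_\xi$-genericity iterate of }Q_t.$$
By Lemma 1, each $Q_t$ is in $\mathcal Q$. For $t\subseteq u$, let $i_{t,u}:Q_t\to Q_u$ be the iteration map. On $\lambda^{<\omega}\times\delta$ define
$$(u,\zeta')\prec(t,\zeta)\iff t\subsetneq u\ \text{ and }\ \zeta'<i_{t,u}(\zeta).$$
This relation is wellfounded, since an infinite descending sequence would give a stack according to $\Sigma_W$ with illfounded direct limit.

**Claim 1.** *The relation $\prec$ belongs to $N$.*

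Cofinal branches of a tree of length $\delta$ are clubs in $\delta$, so $N$ contains at most one such branch for each tree. Thus $N$ can identify $\Sigma_W(\mathcal T)$ uniformly for the trees in the hypothesis.

Given $t$, let $(\mathcal T_t,\mathcal U_t)$ be the comparison of $W$ with $Q_t$, with last model $S_t$. By Lemma 1, the whole indexed family of genericity and comparison trees, omitting branches at stage $\delta$, belongs to $W$. It has hereditary size at most $(\delta^+)^W$ there, so it belongs to $N$.

Since $\mathcal T_t$ is a single normal tree on $W$, the model $N$ computes $j=i^{\mathcal T_t}\restriction\delta$. By Dodd–Jensen,
$$j=(i^{\mathcal U_t}\circ i_{\emptyset,t})\restriction\delta .$$

Now work backwards through the finite stack leading from $W$ through $Q_t$ to $S_t$. Let $e$ be the map of its last tree, restricted to $\delta$. If that tree has length below $\delta$, then $N$ already has $e$. Otherwise $\operatorname{ran}(j)$ is a cofinal subset of $\delta$ contained in $\operatorname{ran}(e)$, so Lemma 2 recovers the last branch and hence $e$. The function $e^{-1}\circ j$ is the composite map of the earlier trees, and we repeat.

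This computes all the maps in the stack, restricted to $\delta$, uniformly in $t$. The claim follows.

**Claim 2.** *The rank of $\prec$ is at least $(\lambda^+)^W$.*

Fix $0<\gamma<(\lambda^+)^W$. Apply (P2) to a surjection of $\lambda$ onto $\gamma$ in $W$, and absorb the ordinal parameter by Gödel pairing. We obtain $k$ and a Skolem term $\tau$ such that every $\beta<\gamma$ has the form
$$\beta=\tau^{M_n(W|\delta)}(\xi,s_k)\quad\text{for some }\xi<\lambda.\tag{2}$$

For $Q\in\mathcal Q$, consider the following $\mathbb B^Q$-name for an ordinal. If the generic set $A$ codes a premouse $a$ and a wellorder of type $\xi$, its value is the value of $\tau(\xi,s_k)$ in $K^{Q[A]}(a)$. If this does not define an ordinal, its value is $0$.

Let $Y^Q$ be the set of possible values of this name. By the chain condition, $\operatorname{otp}(Y^Q)<\delta$. Since $Y^Q$ is uniformly definable over $Q$ from $s_k$,
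$$i_{t,u}(Y^{Q_t})=Y^{Q_u}.\tag{3}$$
If $\beta,\xi$ are as in (2), then (P3) and the genericity of $A_\xi$ give
$$\beta\in Y^{Q_{t^\frown\xi}}\quad\text{for every }t.\tag{4}$$

Call $t$ *$\beta$-stable* if $i_{t,u}(\beta)=\beta$ for all $u\supseteq t$. Extensions of a $\beta$-stable sequence are $\beta$-stable. Every sequence has a $\beta$-stable extension, since moving $\beta$ infinitely often along a stack would make its direct limit illfounded.

If $\beta<\gamma$ and $t$ is $\beta$-stable, then $\beta\in Y^{Q_t}$ by (3) and (4). In that case put
$$\zeta(t,\beta)=\operatorname{otp}(Y^{Q_t}\cap\beta)<\delta .$$

We show by induction on $\beta<\gamma$ that $(t,\zeta(t,\beta))$ has rank at least $\beta$ whenever $t$ is $\beta$-stable. Given $\beta'<\beta$, choose a $\beta'$-stable $u\supsetneq t$. Then $\beta'\in Y^{Q_u}$, so
$$\zeta(u,\beta')<\zeta(u,\beta)=i_{t,u}(\zeta(t,\beta)).$$
Thus $(u,\zeta(u,\beta'))\prec(t,\zeta(t,\beta))$, and the first pair has rank at least $\beta'$. This completes the induction. As $\gamma$ was arbitrary, the claim follows.

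In $N$, the relation $\prec$ is wellfounded and its field has size at most $|\lambda|$. Its rank is therefore below $(\lambda^+)^N$. With Claim 2, this proves (1). ∎

## 4. A lower bound for mice in HOD

**Proposition 4.** *Let $Q$ be a normal iterate of $M$. Let $W$ be suitable, with $a=W|\delta^W\in Q$ lying below the top $n$ Woodin cardinals of $Q$. Then*
$$((\delta^W)^{++})^W\ \ge\ ((\delta^Q)^{++})^Q .$$

*Proof.* Let $i:M\to Q$ be the iteration map and put $\delta=\delta^M$.

First, the ultrafilter derived from $i$ using any element of $Q|\delta^Q$ belongs to $M$. We prove this by induction along the main branch. At limit stages, every element comes from an earlier model and has the same derived ultrafilter as its preimage.

At a successor stage, suppose $y=i_E(g)(c)$, where $E$ is applied to $\mathcal M_\alpha$. By the closeness lemma [MiS, 6.1.5], the component measure $E_c$ belongs to $\mathcal M_\alpha$. Moreover,
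$$y\in i_E(i_{0,\alpha}(X))\iff g^{-1}[i_{0,\alpha}(X)]\in E_c .$$
So $M$ computes the ultrafilter derived from $y$ from the one derived from the pair $(g,E_c)$ at stage $\alpha$. This completes the induction.

Now write $a=i(f)(c)$ with $c\in[\delta^Q]^{<\omega}$. Let $U\in M$ be the ultrafilter derived from $c$. It lives on a set of size less than $\delta$ in $M$. Put $Q_0=\operatorname{Ult}(M,U)$ and $a_0=[f]_U$, and let $\sigma:Q_0\to Q$ be the factor map. Then $\sigma(a_0)=a$, and $\sigma$ fixes each $s_k$. Also $Q_0\subseteq M$ and $\delta^{Q_0}=\delta$, so
$$(\delta^{++})^{Q_0}\le(\delta^{++})^M.\tag{5}$$

Let $K_0=K^{Q_0}(a_0)$. The four structures
$$K_0,\qquad K^Q(a),\qquad M_n(a)=W,\qquad M_n(M|\delta)=M$$
have the same theory in the parameters $s_k$. The three equivalences follow from $\sigma$, from (P3), and from comparison, respectively.

Let $\mu$ be the second cardinal of $K_0$ above $\mathrm{Ord}\cap a_0$. By (P2), every ordinal below $(\delta^{++})^M$ has the form $\tau^M(s_k)$. The assignment $\tau^M(s_k)\mapsto\tau^{K_0}(s_k)$ is therefore a well-defined, order-preserving map from $(\delta^{++})^M$ into $\mu$. With (5), this gives
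$$(\delta^{++})^{Q_0}\le\mu .$$
Apply $\sigma$. By (P3), $\sigma(\mu)=((\delta^W)^{++})^W$, which proves the proposition. ∎

The next lemma uses the model that Schlutzenberg constructed in [S1] for $n=0$.

**Lemma 5.** *For every real $z$ there are $x\ge_T z$ and a normal iterate $Q$ of $M$ such that $\mathrm{HOD}^{M_n(x)}\subseteq Q$, $\delta^Q=\omega_1^{M_n(x)}$, and $Q$ and $M_n(x)$ have the same cardinals above $\delta^Q$.*

*Proof.* We may assume that $z$ computes $M_{n+1}^\#$. Let $Q$ be the $z$-genericity iterate of $M$ for the $\omega$-generator algebra, and put $\theta=\delta^Q$. Then $Q|\theta\in M_n(z)$ and $\theta\le\omega_1^{M_n(z)}$; see [MS, §3].

Let $\mathbb P^Q$ be the finite-support product of $\omega$ copies of $\mathbb B^Q_\omega$. By a result essentially due to Hjorth, this product is $\theta$-cc in $Q$ ([F, Lemma 3.4]; see [S1]). It is weakly homogeneous, because a permutation of coordinates moves any condition off the support of another.

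Choose a $Q$-generic filter for $\mathbb P^Q$ whose first real is $z$, and let $x$ code its sequence of reals. Homogeneity gives $\mathrm{HOD}^{Q[x]}\subseteq Q$. The chain condition preserves all cardinals $\ge\theta$. Since $\theta\le\omega_1^{M_n(z)}\le\omega_1^{M_n(x)}$, it remains to see that $Q[x]$ and $M_n(x)$ have the same universe.

For $n=0$ this follows from $Q|\theta\in L[x]$. For $n>0$ it is the standard rearrangement used in [MS, Lemma 5.1 and Corollary 5.2]. The extension $Q[x]$ reorganizes as $M_n(Q|\theta,x)$. Below their least inaccessibles, this model and $M_n(x)$ are the stacks of $n$-small lower part mice over their respective bases. Each is closed under the lower part operation and contains the base of the other. So they have the same least inaccessible $\kappa$ and the same $V_\kappa$, and both reorganize as $M_n$ over that set. ∎

**Proof of Theorem A.** Take $x,Q$ from Lemma 5 and put $N=M_n(x)$. Let $W$ and $\delta=\omega_2^N$ be as in the theorem. Then $W|\delta\in\mathrm{HOD}^N\subseteq Q$, so Proposition 4 gives
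$$(\delta^{++})^W\ge((\delta^Q)^{++})^Q=\omega_3^N.$$

By (P3), $W|(\delta^{+\omega})^W\subseteq N$. If $N$ contained the branch of every tree in question, Proposition 3 would give
$$(\delta^{++})^W<(\delta^+)^N=\omega_3^N,$$
a contradiction. So $\Sigma_W(\mathcal T)\notin N$ for some such $\mathcal T$.

If $n=0$, any cofinal branch of $\mathcal T$ in $L[x]$ would be wellfounded, since $\delta$ has uncountable cofinality there. By (P1) it would be $\Sigma_W(\mathcal T)$. So there is none.

Finally, the property of $x$ is Turing invariant, and we have shown that it holds cofinally in the Turing degrees. It is also projective. All the relevant objects are coded by countable mice, and by comparison the iterability of $W$ amounts to its sharp embedding into a countable iterate of $M_{n+1}^\#$. Under PD, Martin's cone theorem shows that the property holds on a cone. ∎

**Proof of the Corollary.** Suppose the conjecture holds above $z$, and take $x\ge_T z$ and $Q$ from Lemma 5 with $n=0$. The mouse $W=L[\vec E]$ is $1$-small, since $W\subseteq Q$ and $M_1^\#\notin Q$. Hence $W$ is suitable. The predicate $P$ then supplies a cofinal branch in $L[x]$ through the tree of Theorem A, a contradiction.

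For general $n$, the fragment $\Lambda$ of [MS] includes the branches of all the trees considered in Theorem A. So it cannot belong to $M_n(x)$. ∎

## 5. Fine structure through $\boldsymbol\delta^1_2$

Assume PD and let $n=0$. Write $\theta_x=\omega_1^{L[x]}$ and $v_x=(\boldsymbol\delta^1_2)^{L[x]}$. By CH in $L[x]$, we have $v_x<\omega_2^{L[x]}$.

Call a function of $x$ *invariant* if it is projective in the codes and depends only on $L[x]$. We use Martin's theorem that a projective set which is cofinal in the Turing degrees contains the branches of a pointed perfect tree $T$. Every degree above $T$ contains such a branch.

**Lemma 6.** *For a cone of $x$, whenever $x\in L[x']$ and $\theta_{x'}=\theta_x$, the models $L[x]$ and $L[x']$ satisfy the same formulas $\varphi(\beta)$ for $\beta<v_x$.*

*Proof.* We make three observations.

(a) *An invariant $f$ with $f(x)<\theta_x$ on a cone is constant on a cone.*

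The set of $y=\langle y_0,y_1\rangle$ such that $y_0$ codes a wellorder of type $f(y)$ is cofinal, so it contains the branches of a pointed tree. By $\boldsymbol\Sigma^1_1$-boundedness, $f$ is bounded below $\omega_1^V$ on a cone. Now use the countable completeness of the cone measure.

(b) *If $x\mapsto B_x\subseteq\theta_x$ is invariant, there is $B$ with $B_x=B\cap\theta_x$ on a cone.*

Let $B$ consist of the $\alpha$ that belong to $B_x$ on a cone. If the conclusion failed, then by (a) the least point of disagreement would be constant on a cone. This contradicts the definition of $B$.

(c) *If $f$ is invariant and $f(x)<v_x$ on a cone, there are a real $T$ and a function $\rho$ definable in $L[T]$ from $T$ such that, on a cone,*
$$f(x)<\rho(\theta_x)<(\theta_x^+)^{L[T]}.$$

Choose a pointed tree $T$ such that each $y\in[T]$ codes a $\Sigma^1_2(y)$ relation which, in $L[y]$, is wellfounded of rank greater than $f(y)$. By Shoenfield absoluteness these relations are wellfounded in $V$. Their disjoint sum is a wellfounded $\Sigma^1_2(T)$ relation $R$, whose rank in $L[x]$ exceeds $f(x)$ for $x\ge_T T$.

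For infinite $\theta$, form the Kunen–Martin tree of $R$ from its Shoenfield tree on $\theta$. This tree is wellfounded, belongs to $L[T]$, and has size at most $|\theta|$ there. Let $\rho(\theta)$ be its rank plus one. Then $\rho(\theta_x)$ bounds the rank of $R$ in $L[x]$, proving (c).

Now suppose the lemma fails. By Turing determinacy, it fails for some fixed $\varphi$ on a cone. Let $f(x)<v_x$ be the least $\beta$ at which some $x'$ witnesses the failure. Take $T,\rho$ from (c), and let $e_\theta$ be the $L[T]$-least surjection from $\theta$ onto $\rho(\theta)$. Put
$$B_x=\{\alpha<\theta_x:L[x]\models\varphi(e_{\theta_x}(\alpha))\}.$$
By (b), for $x$ in a cone we have $B_x=B_{x'}$ for all relevant $x'$. So $L[x]$ and $L[x']$ agree about $\varphi(f(x))$, a contradiction. ∎

We use the following part of Schlutzenberg's analysis of the $\omega_1$-cc mantle of $L[x]$ [S2; see §§1–2].

> Let $x\ge_T M_1^\#$, and let $\mathcal F$ consist of the iterates $Q$ of $M_1$ with $Q|\delta^Q\in L[x]$ and $\delta^Q\le\theta_x$. Then $\mathcal F$ is directed, and the $Q$ over which $x$ is extender algebra generic are cofinal in it. Its direct limit $M_\infty$ is an iterate of $M_1$, is definable in $L[x]$ without parameters, and has Woodin cardinal $\delta_\infty\ge\omega_2^{L[x]}$. If $\beta^*=\min_{Q\in\mathcal F}i_{Q,\infty}(\beta)$, then the restriction of $\beta\mapsto\beta^*$ to any $\gamma<\delta_\infty$ belongs to $M_\infty$.

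**Proof of Theorem B.** Take $x\ge_T M_1^\#$ in the cone of Lemma 6. Then $M_\infty\subseteq\mathrm{HOD}^{L[x]}$. Suppose some subset of $v_x$ lies in $\mathrm{HOD}^{L[x]}\setminus M_\infty$. Let $A$ be the least one in the canonical order of HOD. It is defined in $L[x]$ by a formula $\varphi$ without parameters.

Let $Q\in\mathcal F$ have $x$ generic. Then $Q[x]=L[x]$ and $\delta^Q=\theta_x$. As in Lemma 5, there is a $\mathbb P^Q$-extension $L[x']$ of $Q$ with $x\in L[x']$ and $\theta_{x'}=\theta_x$. By Lemma 6 and homogeneity, for $\beta<v_x$,
$$\beta\in A\iff Q\models\text{“}\mathbb P^Q\text{ forces }\varphi(\beta)\text{”}.$$

Given $\beta$, choose such a $Q$ far enough in $\mathcal F$ that $i_{Q,\infty}(\beta)=\beta^*$. By elementarity,
$$\beta\in A\iff M_\infty\models\text{“}\mathbb P^{M_\infty}\text{ forces }\varphi(\beta^*)\text{”}.$$
Since $v_x<\delta_\infty$, this defines $A$ inside $M_\infty$, a contradiction.

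The two models thus have the same power set and the same successor of each cardinal $\kappa\le v_x$. GCH at these cardinals follows from GCH in $M_\infty$. ∎
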